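\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Parametric resurgence of non-linear differential systems and confluence of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Formal solutions of singularly perturbed differential equations have long been expected to be resurgent in the small parameter: their Borel transforms should continue endlessly.
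We prove this for non-linear systems of any dimension whose linearization along the slow curve has eigenvalues with constant ratios.
Resonances, Jordan blocks and small divisors are allowed, and the turning points and singular points may be of any type.
The result applies to the center manifold of an unfolded saddle-node of arbitrary codimension, to rational scalar equations of first order, and to all six Painlev\'e equations.
An explicit rational system shows that parametric resurgence is false without a hypothesis on the eigenvalues.
\end{abstract}

\section{Introduction}

A divergent series solving an analytic differential equation is best understood through its Borel transform, whose singularities produce the Stokes phenomenon.
\'Ecalle's calculus of these singularities is available once the series is known to be \emph{resurgent}, that is, once the Borel transform can be continued indefinitely, on all sheets, past isolated singular points.
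For expansions in the independent variable at an irregular singularity of Poincar\'e rank 1 with invertible linear part, this is a theorem \cite{Ka}.
Much less is known about expansions that involve a parameter.

Such expansions appear in every problem of confluence. A saddle-node of codimension $k$ unfolds to a family
\begin{equation}\label{eq:unfolding}
P_\epsilon(x)\frac{dy}{dx}=My+f(x,\epsilon,y),\qquad P_\epsilon(x)=x^{k+1}+\epsilon_{k-1}x^{k-1}+\ldots+\epsilon_0,
\end{equation}
where $y\in\C^m$, the matrix $M$ is invertible, and $f$ is an analytic germ with $f(0,0,0)=0$ and $D_yf(0,0,0)=0$.
Sternin and Shatalov \cite{SS} proposed to extend resurgent analysis to confluent families.
For $k=1$, Klime\v s \cite{K} constructed bounded solutions attached to both singular points and identified them with Borel sums of the formal solution $\hat y(x,\epsilon)$.
This controls the Borel transform near the rays of summation.
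He noted that the summability theorem does not seem to carry over to $k>1$, where the sectoral solutions of \cite{RT,HLR} are defined on sectors that are too narrow.
He also noted that a blow-up turns the family into a singularly perturbed system
\begin{equation}\label{eq:sp}
h\frac{dy}{dx}=Q(x,h,y).
\end{equation}

Resurgence in $h$ for systems \eqref{eq:sp}, called \emph{parametric} or \emph{co-equational}, was put forward by \'Ecalle \cite{E1}.
He worked out its structure on model problems by means of weighted convolution products \cite{E2,E3}.
Extending the estimates known for ordinary convolutions to these products is proposed as a problem in \cite{S} and \cite{DO}.
Kamimoto and Sauzin \cite[Introduction]{KS} raise the question of endless continuability already for non-linear perturbations of the scalar equation $hy'=\lambda y+hb(x)$.
The closest results we know of are those of Nikolaev \cite{N1}, for the Riccati equation of a Schr\"odinger operator whose quadratic differential has simple zeros, and of Alameddine, Marchal, Nikolaev and Orantin \cite{AMNO}, for the first Painlev\'e equation.
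For the other Painlev\'e equations, and for some general systems, Borel summability in suitable directions is proved in \cite{KK,ALM,N2}.

In this article we prove the following.
\begin{itemize}
\item[i)] Parametric resurgence holds for non-linear systems of any dimension with finitely many turning points and singular points, provided that the eigenvalues of the linearization have constant ratios (Theorem~\ref{thm:main}).
The condition on the eigenvalues is automatic for scalar equations and for the Painlev\'e equations.
If there are no small divisors, infinitely many singular points are allowed, which answers the question of \cite{KS}.
\item[ii)] The formal solution of \eqref{eq:unfolding} is resurgent for every $k$, every invertible $M$, and every value of $\epsilon$, including those where singular points coalesce (Theorem~\ref{thm:cm}).
\item[iii)] If the ratios are not constant, the singularities of the Borel transform can accumulate at a finite point, even for a rational system with $m=2$ (Theorem~\ref{thm:counter}).
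\end{itemize}

We expand the Borel transform in integrals indexed by trees, in the spirit of \cite{E2,Ka}.
Following Sauzin \cite{S} and \cite{KS}, we continue each integral by moving its simplex of integration with a non-autonomous flow.
The difficulty is to find a flow whose exceptional values lie in a finite set, and whose Lipschitz constant is bounded, independently of the tree.
We obtain it by cutting the tree at random, translating the pieces, and averaging.
Random partitions are a known source of dimension-free Lipschitz bounds in metric geometry \cite{LN}.
Small divisors are avoided by showing that only boundedly many branches of a tree can be caught by the singular points in a given time.

\section{Statement of results}

Notation: $\N=\{0,1,\ldots\}$. For $l\in\N^m$ we write $|l|=\sum l_j$, $y^l=\prod y_j^{l_j}$ and $l\cdot\lambda=\sum l_j\lambda_j$. Paths are Lipschitz.

\subsection{Endless continuation for singularly perturbed systems}

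Fix an integer $k\geq1$ and put $h=r^k$. To a series $\hat y=\sum_\nu y_\nu r^\nu$ we associate its Borel transforms with respect to $h$,
$$\Cal B_\alpha[\hat y](\xi)=\sum_{q\geq0}y_{\alpha+kq}\,\frac{\xi^q}{q!},\qquad \alpha=0,\ldots,k-1.$$
For $k=1$ there is only one, denoted by $\Cal B[\hat y]$. Its derivative is the customary Borel transform.

\begin{definition}[cf.\ \cite{KS}]\label{def:endless}
A germ at $0\in\C$ is \emph{endlessly continuable} if for each $R>0$ there is a finite set $\Omega_R\subset\C$ such that the germ continues analytically along every path of length $<R$ that starts at $0$ and afterwards avoids $\Omega_R$.
A series $\hat y$ is \emph{resurgent} if all the $\Cal B_\alpha[\hat y]$ converge near $0$ and are endlessly continuable.
\end{definition}

Let $X$ be a connected Riemann surface, and $\theta\not\equiv0$ a holomorphic 1-form on $X$ such that the metric $|\theta|$ is \emph{complete}.
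The basic example is a compact surface with a meromorphic form, with the poles removed.
Let $D\subset X$ be a closed discrete set containing the zeros of $\theta$, and let $\widetilde X$ be the universal covering of $X\sminus D$.
We consider a system
\begin{equation}\label{eq:system}
h\,dy=F(z,r,y)\,\theta,\qquad h=r^k,\quad (z,r,y)\in\widetilde X\times\C\times\C^m,
\end{equation}
where $F$ is holomorphic on a neighborhood of $\widetilde X\times\{0\}\times\{0\}$ and $F(z,0,0)=0$.
We assume that
\begin{equation}\label{eq:spectrum}
\text{the eigenvalues $\lambda_1,\ldots,\lambda_m$ of $D_yF(z,0,0)$ are constant and non-zero.}
\end{equation}
The system then has a unique formal solution $\hat y(z,r)=\sum_{\nu\geq1}y_\nu(z)r^\nu$, with coefficients holomorphic on $\widetilde X$. Put
$$\Gamma=\Z\lambda_1+\ldots+\Z\lambda_m,\qquad \Gamma^+=\N\lambda_1+\ldots+\N\lambda_m.$$

\begin{theorem}[Parametric resurgence]\label{thm:main}
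Consider a system \eqref{eq:system} satisfying \eqref{eq:spectrum}. Suppose that at least one of the following holds:
\begin{itemize}
\item[(a)] the set $D$ is finite;
\item[(b)] the non-zero numbers among $\lambda_j-l\cdot\lambda$, $l\in\N^m$, are bounded away from $0$.
\end{itemize}
Then $\hat y(z_0,r)$ is resurgent for every $z_0\in\widetilde X$.
The sets $\Omega_R$ can be chosen to depend only on $X,\theta,D,z_0,\lambda$ and $R$. They consist of finite sums
\begin{equation}\label{eq:values}
\sum_i n_i\int_{c_i}\theta,\qquad n_i\in\Gamma,\quad \sum_in_i\in\Gamma^+,
\end{equation}
where the $c_i$ are paths in $X$ from the projection of $z_0$ to points of $D$.
\end{theorem}

The proof occupies Sections~\ref{sec:trees}--\ref{sec:borel}.

\begin{remark}
Condition (b) holds for every spectrum of Poincar\'e type, in particular for $m=1$.
The case $X=\C$, $\theta=dx$, $m=1$ is the one asked about in \cite{KS}.

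Nothing is assumed about the behavior of $F$ near $D$ or at infinity.
No bound on the growth in $\xi$ can hold in this generality: for $hy'=y+hb(x)$ one has $\partial_\xi\Cal B[\hat y]=-b(x+\xi)$.
Accordingly, and unlike in \cite{N1,AMNO}, Borel summability is not part of our statements.
\end{remark}

\subsection{Center manifold of an unfolded saddle-node of arbitrary codimension}

Let $\C^*$ act on the space of $(x,\epsilon)$ by
$$r\cdot(x,\epsilon)=(rx,\ r^2\epsilon_{k-1},\ldots,r^{k+1}\epsilon_0).$$
The derivation $P_\epsilon\frac{\partial}{\partial x}$ raises the weight by $k$.
Hence \eqref{eq:unfolding} has a unique formal solution $\hat y=\sum_{\nu\geq1}Y_\nu(x,\epsilon)$, where $Y_\nu$ is a quasi-homogeneous polynomial of weight $\nu$. Define
$$U(x,\epsilon)=\sum_{\nu\geq1}\frac{Y_\nu(x,\epsilon)}{\lfloor\nu/k\rfloor!}.$$
For $k=1$, the unfolded center manifolds of \cite{K} are Laplace transforms of this function.

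\begin{theorem}\label{thm:cm}
The series $U$ converges near the origin.
For each $(x,\epsilon)\in\C^{k+1}$ with $P_\epsilon(x)\neq0$ and each $R>0$ there is a finite set $\Sigma\subset\C$ with the following property.
If a path $s(\tau)$ of length $<R$ starts at $0$ and afterwards avoids $\Sigma$, then $U$ continues analytically along $s(\tau)\cdot(x,\epsilon)$, as a function of all its $k+1$ variables.
Every $s\in\Sigma$ satisfies
$$s^k=(l\cdot\lambda)\int_x^\infty\frac{dx}{P_\epsilon}+\sum_{j=1}^m\lambda_j\omega_j,\qquad l\in\N^m,$$
where the $\lambda_j$ are the eigenvalues of $M$ and the $\omega_j$ are periods of $\frac{dx}{P_\epsilon}$.
\end{theorem}

The polynomial $P_\epsilon$ may have multiple roots here. In particular, the continuation is analytic across the discriminant.

\subsection{Algebraic systems and the Painlev\'e equations}

\begin{corollary}\label{cor:alg}
Let $Q$ in \eqref{eq:sp} be rational, and let $y_0(x)$ be an algebraic solution of $Q(x,0,y)=0$.
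Suppose that for generic $x$ the map $Q$ is holomorphic at $(x,0,y_0(x))$ and the matrix $J(x)=D_yQ(x,0,y_0(x))$ is invertible.
If the eigenvalues of $J(x)$ have constant ratios, then the formal solution $y_0(x)+O(h)$ is resurgent for all but finitely many $x$.

The condition on the ratios always holds for scalar equations and for Hamiltonian systems with one degree of freedom.
In particular, the 0-parameter solutions of the six Painlev\'e equations with a small parameter are resurgent.
\end{corollary}

\begin{proof}
Let $\lambda(x)$ be an eigenvalue of $J(x)$ and put $\theta=\lambda\,dx$.
Let $X$ be the compact Riemann surface of the algebraic functions $y_0$ and $\lambda$, with the poles of $\theta$ removed.
The translation by $y_0$ gives a system \eqref{eq:system} with $k=1$ and
$F=\lambda^{-1}\big(Q(x,h,y_0+y)-hy_0'\big)$.
It satisfies the hypotheses of Theorem~\ref{thm:main} with a finite set $D$.
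In the Hamiltonian case $J$ has trace zero, so its eigenvalues are $\pm\lambda$.
The rational Hamiltonians of the Painlev\'e equations are listed in \cite[Section~1.2]{ALM}.
Their 0-parameter solutions are by definition the formal solutions on branches with $J$ invertible.
\end{proof}

\subsection{Formal normalization}

Theorem~\ref{thm:main} also controls the system transversally to $\hat y$.
Suppose that $D_yF(z,0,0)=\Lambda=\mathrm{Diag}(\lambda_1,\ldots,\lambda_m)$.
Give the monomial $u^le_j$ the weight $\lambda_j-l\cdot\lambda$, and call it \emph{resonant} if its weight is zero.

\begin{corollary}\label{cor:normal}
Let $D$ be finite.
There is a unique formal transformation $y=u+S(z,r,u)$, with $S(z,0,u)=O(|u|^2)$ and no resonant monomial in $S$, that brings \eqref{eq:system} to a system $h\,du=\widehat F(z,r,u)\,\theta$ containing only resonant monomials.
The coefficient of each $u^l$ in $S$ is resurgent at every point of $\widetilde X$.
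\end{corollary}

\begin{proof}
The conjugacy equation is $h\frac{dS}{\theta}+\widehat F+D_uS\cdot\widehat F=F(z,r,u+S)$, and $D_uS\cdot\widehat F$ contains no resonant monomial.
Let $\Pi$ be the projection on resonant monomials. The equation splits into $\widehat F=\Pi F(z,r,u+S)$ and
$$h\tfrac{dS}{\theta}=(1-\Pi)F(z,r,u+S)-D_uS\cdot\Pi F(z,r,u+S).$$
Constant monomials are not resonant. Therefore the coefficients of $S$ up to any given degree in $u$ satisfy a closed finite system.
For $r=0$ its right side has a unique zero $S_0=O(|u|^2)$, found by recursion on the degree.
The linearization at $S_0$ sends a homogeneous $S_1$ to $\Lambda S_1-D_uS_1\cdot\Lambda u$ plus terms of higher degree.
Its eigenvalues are thus non-zero weights, and Theorem~\ref{thm:main}\,(a) applies to $S-S_0$.
\end{proof}

\subsection{Systems with non-proportional eigenvalues}

\begin{theorem}\label{thm:counter}
For every $x\in\C$ of sufficiently large modulus, the formal solution $\hat y=O(h)$ of
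\begin{equation}\label{eq:counter}
h\frac{dy_1}{dx}=-2xy_1+\frac{2h}{x},\qquad h\frac{dy_2}{dx}=y_2-\frac{y_1}{x^2(1-y_1)}
\end{equation}
is not resurgent. One branch of $\Cal B[\hat y_2]$ is singular at all the points $\xi=-x-\frac1{4n}$, $n\geq1$, and these are reached by paths of bounded length.
\end{theorem}

With $X=\C$, $\theta=dx$ and $D=\{0\}$, this system satisfies every hypothesis of Theorem~\ref{thm:main}\,(a), except that its eigenvalues $\lambda_1=-2x$ and $\lambda_2=1$ are not both constant.
The singularities come from the points where $n\lambda_1=\lambda_2$, which accumulate at the turning point $x=0$.

\section{Preliminaries on tree expansions}\label{sec:trees}

Fix $z_0\in\widetilde X$, and let $t$ be the primitive of $\theta$ with $t(z_0)=0$.
Distances are measured with $|\theta|$, and tangent vectors are identified with complex numbers by means of $dt$.
For $|u|<\dist(z,D)$, we denote by $z+u$ the end of the straight segment from $z$ along which $t$ increases by $u$.
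It exists by completeness, and it is holomorphic in $u$.

The ring $\Cal O(\widetilde X)$ is a B\'ezout domain.
So an eigenvector of $D_yF(z,0,0)$ over its field of fractions can be made unimodular and completed to an invertible matrix.
By induction, a holomorphic linear change of $y$ makes $D_yF(z,0,0)$ upper triangular. The derivative of this change contributes only $O(h)$ to $F$.
We can therefore write \eqref{eq:system} as
\begin{equation}\label{eq:triangular}
(h\partial_t-\lambda_j)\,y_j=\sum_{\nu,l}f_{j,\nu,l}(z)\,r^\nu y^l,
\end{equation}
where $f_{j,0,0}=0$, and $f_{j,0,e_i}=0$ for $i\leq j$.

\begin{definition}[Tree integrals]
A \emph{tree} is a finite rooted tree $T=\{v_1,\ldots,v_n\}$, with top vertex $v_1$, in which each vertex $v$ has a color $j(v)\in\{1,\ldots,m\}$. We write $\lambda_v=\lambda_{j(v)}$.
We attach an extra vertex $o\notin T$ as the parent of $v_1$.
The parent of $v$ is denoted by $v^-$, and the edge from $v^-$ to $v$ is also called $v$.
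The set consisting of $v$ and its descendants is $T_v$.

For small $s\in\C^T$ put
$$z_v(s)=z_0+\sum_{v':\ v\in T_{v'}}\frac{s_{v'}}{\lambda_{v'}}.$$
Let $\Delta=\{\sigma\in\R^T\mid\sigma_v\geq0,\ \sum\sigma_v=1\}$. Given functions $f_v$ holomorphic near $z_0$, define
\begin{equation}\label{eq:IT}
I_T(\xi)=\frac{\xi^{n-1}}{\prod_v\lambda_v}\int_\Delta\prod_{v\in T}f_v\big(z_v(\xi\sigma)\big)\,d\sigma_{v_2}\cdots d\sigma_{v_n}.
\end{equation}
\end{definition}

Negative powers of $\partial_\xi$ will denote iterated integration from $0$.

\begin{lemma}\label{lem:expansion}
There are finite families $\Cal T_{j,\nu}$ of trees, equipped with functions $f_v\in\Cal O(\widetilde X)$, such that the $j$-th component of the formal solution at $z_0$ satisfies
\begin{equation}\label{eq:expansion}
\Cal B_\alpha[\hat y_j]=\sum_{\nu\equiv\alpha\bmod k}\ \sum_{T\in\Cal T_{j,\nu}}(-1)^{|T|}\,\partial_\xi^{\,|T|-1-\lfloor\nu/k\rfloor}I_T
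\end{equation}
as formal series in $\xi$. Moreover $|T|\leq2m\nu$ for $T\in\Cal T_{j,\nu}$, and for each relatively compact $\Cal V\subset\widetilde X$ there is a constant $C$ with
$$\sum_{T\in\Cal T_{j,\nu}}\ \prod_{v\in T}\sup_{\Cal V}|f_v|\leq C^\nu.$$
\end{lemma}

\begin{proof}
Consider planar trees in which the children of each vertex are listed in non-decreasing order of color, and each vertex carries an exponent $\nu_v\in\N$.
Let $l_v\in\N^m$ count the children of $v$ by color, and put $f_v=f_{j(v),\nu_v,l_v}$.
The family $\Cal T_{j,\nu}$ consists of those with $j(v_1)=j$, $\sum\nu_v=\nu$ and all $f_v\not\equiv0$.

We solve \eqref{eq:triangular} by iteration, using
$$(h\partial_t-\lambda)^{-1}g\,(z)=-\frac1\lambda\sum_{q\geq0}h^q\,\partial_s^q\,g(z+s/\lambda)\big|_{s=0}.$$
This writes $\hat y_j(z_0,r)$ as a sum over trees. A tree $T\in\Cal T_{j,\nu}$ with $n$ vertices contributes $(-1)^nr^\nu\sum_qc_qh^q$, where
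$$c_q=\frac1{\prod_v\lambda_v}\sum_{\mathbf q\in\N^T,\ |\mathbf q|=q}\partial_s^{\mathbf q}\prod_vf_v(z_v(s))\Big|_{s=0}.$$
Dirichlet's formula $\int_\Delta\sigma^{\mathbf q}\,d\sigma=\frac{\mathbf q!}{(|\mathbf q|+n-1)!}$ gives $I_T=\sum_qc_q\frac{\xi^{q+n-1}}{(q+n-1)!}$. This proves \eqref{eq:expansion}.

At most $\nu$ vertices have $\nu_v\geq1$, and these include all the leaves.
Hence fewer than $\nu$ vertices have two or more children.
Every remaining vertex has a single child, of larger color, so such vertices form runs of length at most $m-1$.
Thus $n\leq2m\nu$.
For given $n$ and $\nu$ there are at most $4^nm^n2^{n+\nu}$ trees.
Since $\sum_v|l_v|=n-1$, the last assertion follows from the Cauchy inequalities $\sup_{\Cal V}|f_{j,\nu,l}|\leq C^{1+\nu+|l|}$.
\end{proof}

Theorem~\ref{thm:main} will follow from the next statement, in which all the data are independent of the tree.

\begin{proposition}[Uniform continuation of tree integrals]\label{prop:uniform}
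Assume (a) or (b). For each $R>0$ there is a finite set $\Omega_R$ of numbers \eqref{eq:values} with the following property.
Let $\gamma$ be a path of length $<R$ that starts at $0$ and afterwards avoids $\Omega_R$.
Then there are a relatively compact open set $\Cal V\subset\widetilde X$ containing $z_0$, and constants $C,\zeta_0>0$, such that for every tree $T$ with $n$ vertices and all bounded $f_v\in\Cal O(\Cal V)$, the germ $I_T$ continues along $\gamma$.
Each germ so obtained is holomorphic on a disc of radius $\zeta_0$, and satisfies there
$$|I_T|\leq\frac{C^n}{(n-1)!}\prod_{v\in T}\sup_{\Cal V}|f_v|.$$
\end{proposition}

\section{The vector field associated to a tree}\label{sec:field}

Throughout this section $R>0$ is fixed.

\subsection{Normalization and notation}

We replace $X$ by its universal covering, which does not change $\widetilde X$. Then $t$ is a function on $X$.
We write $z_0$ also for its projection to $X$.
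By the Hopf--Rinow theorem for length spaces, the closed balls $B(z,a)\subset X$ are compact, and any two points are joined by a minimizing geodesic.

The substitution $(\theta,F)\mapsto(c\theta,F/c)$, $c\geq1$, does not change the system.
It multiplies distances by $c$, divides the $\lambda_j$ by $c$, and leaves the numbers \eqref{eq:values} unchanged.
For fixed $f_v$ it multiplies $I_T$ by $c^n$.
Taking $c$ large, we arrange the following for a subset $D'\subset D$:
\begin{quote}
the balls $B(p,20)$, $p\in D'$, are pairwise disjoint, they contain neither $z_0$ nor a second point of $D$, and each is an embedded flat cone on which $\dist(z,p)=|t(z)-t(p)|$.
\end{quote}
In case (a) we take $D'=D$, choosing $c$ before passing to the covering.

In case (b), let $\kappa>0$ be the infimum of the moduli of the non-zero numbers $\lambda_j-l\cdot\lambda$, and take $D'=D\cap B(z_0,3R/\kappa+50)$.
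In the original metric this ball shrinks as $c$ grows. So $D'$ stays in a fixed finite set, and a suitable $c$ exists.
In this case we only consider vertices placed in $B(z_0,3R/\kappa+25)$; Lemma~\ref{lem:apriori}\,(ii) will show that the flow never reaches the boundary of this ball.
In both cases, therefore, a point of $D$ within distance 20 of a vertex belongs to $D'$.

Let $d\geq1$ be an integer, to be chosen later. In case (a), let $\kappa$ be the least modulus of the non-zero numbers $\lambda_j-l\cdot\lambda$ with $|l|\leq d$.
Put $\lambda_*=\min|\lambda_j|$ and $\rho=\min\{20,\dist(\cdot,D)\}$.

\emph{In this section, constants $C$ depend only on $\lambda$ and on fixed cut-off functions. Constants $C_d$ may also depend on $d$. No constant depends on the tree.}

A \emph{configuration} of $T$ is a family $(z_v)\in(X\sminus D)^T$, completed by $z_o=z_0$. Put
$$\rho_v=\rho(z_v),\qquad w_v=\dist(z_v,z_{v^-}),\qquad L_v=\sum_{v'\in T_v}w_{v'},\qquad L=L_{v_1}.$$
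If $w_v<\rho_v$, the geodesic from $z_v$ to $z_{v^-}$ misses $D$, and so
\begin{equation}\label{eq:short}
w_v=|t(z_v)-t(z_{v^-})|.
\end{equation}

For $a\in\C^T$, completed by $a_o=0$, define
$$\|a\|=\sum_{v\in T}|a_v-a_{v^-}|\ \geq\ \max_v|a_v|,\qquad \br a=\sum_{v\in T}\lambda_v(a_v-a_{v^-}).$$
A function $\varphi$ on $X$ with $\varphi(z_0)=0$ is identified with the family $(\varphi(z_v))$.
The \emph{phase} of a configuration is $\Phi=\br t$. It equals $\xi$ on the configurations occurring in \eqref{eq:IT}.

The group $\Gamma$ is a lattice in the finite-dimensional space $\Gamma\otimes_\Z\R$, on which we fix a norm $|\cdot|_\Gamma$.
For real $a$, the sum defining $\br a$ can be formed in this space, and we then denote it by $\br a_\Gamma$.
Its image under the natural linear map $\Gamma\otimes_\Z\R\to\C$ is $\br a$. Both are bounded by $C\|a\|$.

A \emph{cluster} is a non-empty connected set $K\subset T$.
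We denote its top vertex by $v(K)$, and put
$$\partial K=\{v\in T\sminus K\mid v^-\in K\},\qquad \ell(K)=\sum_{v\in K\sminus\{v(K)\}}w_v,$$
$$\mu(K)=\br{\one_K}=\lambda_{v(K)}-\sum_{v\in\partial K}\lambda_v\in\Gamma.$$
The set $\partial K$ is an \emph{antichain}: none of its elements descends from another.
The cluster is \emph{terminal} if $\partial K=\emptyset$, that is, if $K=T_v$ for some $v$. In that case $|\mu(K)|\geq\lambda_*$.

\subsection{Construction of the vector field}

Translating a cluster $K$ changes $\Phi$ at the rate $\mu(K)$.
Away from $D$ we shall translate short clusters, with weights that vanish when the translation would separate two adjacent coinciding vertices.
Near $D$ we shall use a dilation.

Fix a smooth non-decreasing function $\chi$, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,+\infty[$.

\begin{definition}\label{def:field}
Cut each edge $v$ independently with probability $\pi_v=1-e^{-w_v}$.
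A cluster $K$ is one of the resulting components of $T\cup\{o\}$ with probability
$$\pi(K)=\pi_{v(K)}\,e^{-\ell(K)}\prod_{v\in\partial K}\pi_v.$$
Put
$$\beta(K)=\chi\big(2-2\ell(K)\big)\cdot
\begin{cases}
\chi(\rho_{v(K)}-2)&\text{if $K$ is terminal},\\
\chi(\rho_{v(K)}-7)&\text{if $1\leq|\partial K|\leq d$ and $\mu(K)\neq0$},\\
0&\text{otherwise}.
\end{cases}$$
Let $E$ be the function equal to $\chi(11-\dist(z,p))\,(t(z)-t(p))$ on each $B(p,20)$, $p\in D'$, and to $0$ elsewhere.
With $\operatorname{sg}(K)=\overline{\mu(K)}/|\mu(K)|$, and with sums over the clusters having $\mu(K)\neq0$, define
\begin{gather*}
A=\sum_K\pi(K)\beta(K)\operatorname{sg}(K)\,\one_K,\qquad W=A+\frac{\overline{\br E}}{1+|\br E|}\,E,\\
G=\br W=\sum_K\pi(K)\beta(K)|\mu(K)|+\frac{|\br E|^2}{1+|\br E|}.
\end{gather*}
Where $G>0$ we put $V=W/G$. This vector field on the space of configurations satisfies $d\Phi(V)=1$.
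\end{definition}

A cluster with $\beta(K)>0$ has $\ell(K)<1$. Its vertices lie in $\{\rho>1\}$, and in $\{\rho>6\}$ if it is not terminal. Also
\begin{equation}\label{eq:mass}
\sum_{K\text{ terminal}}\pi(K)\beta(K)\leq\frac G{\lambda_*},\qquad \sum_K\pi(K)\beta(K)\leq\frac G\kappa.
\end{equation}
Let $W'$ be obtained from $W$ by omitting the terminal clusters from $A$.

\begin{lemma}\label{lem:lipschitz}
(i) One has $|W_v|\leq C\rho_v$ and $|W_v-W_{v^-}|\leq Cw_v$. The same holds for $W'$.

(ii) Given $L_0,\rho_0,g>0$, there is a constant $C'$, independent of $T$, with the following property.
Along any Lipschitz curve of configurations in the open set $\{L<L_0,\ \min_v\rho_v>\rho_0,\ G>g\}$, one has $\|\delta V\|\leq C'\|\delta t\|$ almost everywhere, where $\delta$ denotes the derivative along the curve.
\end{lemma}

\begin{proof}
(i) For a set $\omega$ of cut edges, let $A^\omega$ be the sum of $\beta(K)\operatorname{sg}(K)\one_K$ over the components not containing $o$. Then $A=\mathbb E[A^\omega]$.
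The family $A^\omega$ is bounded by 1 and is constant on components.
Hence $|A_v|\leq1$ and $|A_v-A_{v^-}|\leq2\pi_v\leq2w_v$. Moreover $A_v=0$ if $\rho_v\leq1$.
This remains true if the terminal clusters are omitted.
Finally, $E$ is Lipschitz on $X$ and $|E|\leq\rho$.

(ii) All the quantities involved are locally Lipschitz functions of the configuration. Normalize $\|\delta t\|=1$.
At most $L_0/\rho_0$ edges have $w_v\geq\rho_0$, and for these $|\delta w_v|\leq2$. The others satisfy \eqref{eq:short}.
Thus $\sum_v|\delta w_v|\leq1+2L_0/\rho_0$. Since also $|\delta\rho_v|\leq1$, the numbers $\sum_v|\delta\pi_v|$ and $|\delta\beta(K)|$ are bounded.
Differentiating the expectation, as in the Margulis--Russo formula, gives
$$\delta A=\sum_v\delta\pi_v\ \mathbb E\big[A^{\omega\cup\{v\}}-A^{\omega\sminus\{v\}}\big]+\sum_K\pi(K)\,\delta\beta(K)\operatorname{sg}(K)\,\one_K.$$
Changing the state of one edge affects at most three components, and $\|\one_K\|=1+|\partial K|\leq d+1$ for each cluster that contributes.
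Furthermore $\sum_K\pi(K)\leq\sum_v\pi_v\leq L_0$.
Hence $\|\delta A\|$ is bounded. The same argument bounds the derivative of $\sum_K\pi(K)\beta(K)|\mu(K)|$.

The differential $DE$, read in the coordinate $t$, is the identity near $D'$. It is bounded and Lipschitz on $X$.
Since $\delta E_v=DE(z_v)\,\delta t_v$, we get $\|\delta E\|\leq C(1+L_0)$, which also bounds $\delta\br E$.
Together with $\|E\|+\|W\|\leq CL_0$ and $G>g$, this proves (ii).
\end{proof}

\begin{lemma}\label{lem:terminal}
Let $\Cal A$ be an antichain such that, for each $v\in\Cal A$, the vertices of $T_v$ lie in $\{\rho\geq3\}$. Then
$$\sum_{v\in\Cal A}\min\{1,L_v\}\leq 4G/\lambda_*.$$
\end{lemma}

\begin{proof}
Fix $v\in\Cal A$ and let $Y=\{v'\in T_v\mid\ell(T_{v'})\leq\frac12\}$.
Then $\sum_{v'\in Y}w_{v'}\geq\min\{L_v,\frac12\}$.
Indeed, either $Y=T_v$, or there is a vertex of $T_v\sminus Y$ all of whose proper descendants are in $Y$, and these have total length $>\frac12$.

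So some edge of $Y$ is cut with probability at least $\frac14\min\{1,L_v\}$.
When this happens, a lowest cut edge of $Y$ is the top of a terminal component $K\subset T_v$ with $\beta(K)=1$.
The sets $T_v$, $v\in\Cal A$, are disjoint, so the first inequality of \eqref{eq:mass} concludes the proof.
\end{proof}

\subsection{Quantities that stay bounded along the flow}

The total length $L$ may grow quickly where $G$ is small. We now introduce quantities whose growth does not depend on $G$.

Fix a smooth non-decreasing function $q$ on $]0,+\infty[$, equal to $\log$ on $]0,7]$ and constant on $[8,+\infty[$. For $p\in D'$ put
$$q_p(z)=q(\dist(z,p)),\qquad \psi_p(z)=\chi(12-\dist(z,p)).$$
Write $\overline T_v=T_v\cup\{v^-\}$, and define
$$\osc_v=\max_{p\in D'}\ \max_{a,b\in\overline T_v}\big(q_p(z_a)-q_p(z_b)\big),\qquad
N=\max_{\Cal A}\sum_{v\in\Cal A}\min\{\osc_v,\log2\},$$
where $\Cal A$ runs over all antichains, and $\osc_v=0$ if $D'$ is empty.

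Suppose that $\osc_v<\log2$. We call $v$ \emph{inner} if all vertices of $\overline T_v$ lie in one ball $B(p,6)$, and \emph{outer} otherwise.
If one of these vertices lies in $B(p,3)$, then all of them lie in $B(p,6)$. Therefore
\begin{equation}\label{eq:outer}
\text{if $v$ is outer, all vertices of $\overline T_v$ lie in $\{\rho>3\}$.}
\end{equation}

By a \emph{trajectory} we mean a locally Lipschitz curve of configurations in $\{G>0\}$, defined on a time interval of length $\leq R$, which starts with $L\leq1$ and satisfies
$$\dot z_v=e(\tau)\,V_v\qquad(v\in T)$$
for some measurable complex function $e$ with $|e|\leq1$.

\begin{lemma}\label{lem:apriori}
There is a constant $C_0$, \emph{independent of $d$}, such that along every trajectory
\begin{itemize}
\item[(i)] $N\leq C_0R$;
\item[(ii)] $\dist(z_v,z_0)\leq R_1:=3R/\kappa+23$ for all $v$;
\item[(iii)] $|\br{\psi_p}_\Gamma|_\Gamma\leq C_dR$ for all $p\in D'$.
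\end{itemize}
\end{lemma}

\begin{proof}
Initially all vertices are in $B(z_0,1)$, so that $N=0$ and $\br{\psi_p}_\Gamma=0$.

(i) Locally in time, $N$ is built from finitely many Lipschitz functions by sums, maxima and minima.
So at almost every time there is an antichain $\Cal A$, with $\osc_v<\log2$ for $v\in\Cal A$, and there are $a_v,b_v\in\overline T_v$ and $p_v\in D'$, such that $G\dot N=\sum_{v\in\Cal A}\Theta_v(W)$, where
$$\Theta_v(W)=Dq_{p_v}(z_{a_v})(eW_{a_v})-Dq_{p_v}(z_{b_v})(eW_{b_v}).$$
The forms $\Theta_v$ are real-linear. The differentials $Dq_p$ are bounded and Lipschitz on $\{\rho\geq1\}$, uniformly in $p$.

Let $K$ be a terminal cluster with $\beta(K)>0$. For any $p$, consider the family $\one_K(v')\,Dq_p(z_{v'})(e\operatorname{sg}(K))$, indexed by $v'$.
Its increment is at most $C$ along the edge $v(K)$, at most $Cw_{v'}$ along any other edge $v'\in K$, and zero along the remaining edges.
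The paths in the tree from $a_v$ to $b_v$, $v\in\Cal A$, have no edge in common.
Hence $\sum_{v\in\Cal A}|\Theta_v(\operatorname{sg}(K)\one_K)|\leq C(1+\ell(K))\leq2C$.
By the first inequality of \eqref{eq:mass}, $\sum_v|\Theta_v(W-W')|\leq CG$.

It remains to consider $W'$.
If $v$ is inner, with $\overline T_v$ placed in $B(p,6)$, then $W'=c\,(t-t(p))$ on $\overline T_v$ for a single constant $c$.
Thus $Dq_p(eW')=\Re(ec)$ at all these vertices, while the other $Dq_{p'}$ vanish there. So $\Theta_v(W')=0$.
If $v$ is outer, then \eqref{eq:outer} and Lemma~\ref{lem:lipschitz}\,(i) give $|\Theta_v(W')|\leq C\min\{1,L_v\}$.
By Lemma~\ref{lem:terminal}, the sum of these terms is at most $CG$.
We conclude that $\dot N\leq C_0$. None of the constants used depends on $d$.

(ii) Outside the balls $B(p,11)$ one has $E=0$, so a vertex moves there with speed $\leq1/\kappa$, by \eqref{eq:mass}.
These balls have diameter $\leq22$ and mutual distances $\geq18$. A vertex therefore visits at most $1+\frac R{18\kappa}$ of them.
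Its displacement is at most $\frac R\kappa+22\big(1+\frac R{18\kappa}\big)\leq\frac{3R}\kappa+22$.

(iii) Since $D\psi_p$ vanishes on the support of $E$,
$$G\,\tfrac d{d\tau}\br{\psi_p}_\Gamma=\sum_K\pi(K)\beta(K)\,\big\langle\one_K\cdot D\psi_p(e\operatorname{sg}(K))\big\rangle_\Gamma.$$
If $\beta(K)>0$, the family inside the last bracket has norm at most $C(1+|\partial K|+\ell(K))\leq C_d$.
Now apply the second inequality of \eqref{eq:mass}.
\end{proof}

\subsection{Almost critical configurations}

The next lemma says that when $G$ is small, the tree behaves as if it were collapsed onto $D$. No bound on $L$ is required.

\begin{lemma}\label{lem:critical}
There is a constant $g_d>0$ with the following property.
If a configuration satisfies $N\leq d\log2$ and $G\leq g_d$, then there are $n_p\in\Gamma$, $p\in D'$, such that
$$\Big|\br\varphi_\Gamma-\sum_pn_p\,\varphi(p)\Big|_\Gamma\leq C_d\,G$$
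for every real 1-Lipschitz function $\varphi$ on $X$ that vanishes at $z_0$ and is constant on each ball $B(p,10)$, $p\in D'$.
Moreover $\sum_pn_p\in\Gamma^+$, and $n_p=0$ unless $B(p,8)$ contains a vertex.
\end{lemma}

\begin{proof}
\emph{The skeleton.}
The set $\Cal S=\{v\mid\osc_v\geq\log2\}$ contains the ancestors in $T$ of each of its elements.
Its antichains have at most $d$ elements. So it has at most $d$ leaves, and it can be partitioned into at most $d$ descending paths.
Its complement is a disjoint union of maximal subtrees $T_v$, which we call \emph{twigs}. A twig $T_v$ is inner or outer according as $v$ is.
By \eqref{eq:outer} and Lemma~\ref{lem:terminal}, if $g_d\leq\lambda_*/16$ then
\begin{equation}\label{eq:twigs}
\sum_{\text{outer twigs }T_v}L_v\leq 4G/\lambda_*\leq\tfrac14.
\end{equation}

\emph{Random marks on the skeleton.}
Let $\eta=\frac1{16d}$. Going down each of the paths, divide its edges into consecutive blocks, closing a block as soon as its total length reaches $\eta$. A last incomplete block may remain.
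In each complete block mark one edge, independently of the other blocks, as follows.
If the last edge of the block has length $\geq\eta$, mark it.
Otherwise the block has length in $[\eta,2\eta[$, and we mark one of its edges with probability proportional to its length.

The unmarked edges of any block have total length $<2\eta$.
An edge $v$ is marked with probability at most $\min\{1,w_v/\eta\}\leq2\pi_v/\eta$.
Marks in one block exclude each other, and marks in different blocks are independent.
Hence any given distinct edges are all marked with probability at most the product of their numbers $2\pi_v/\eta$.

For $v\in T$, let $K_v$ be the cluster consisting of $v$ and of the descendants joined to $v$ by unmarked edges.
Then $\partial K_v$ is an antichain of marked edges, so $|\partial K_v|\leq d$ and $|\mu(K_v)|_\Gamma\leq C_d$.

Let $\Cal S'=\{v\in\Cal S\mid\rho_v\geq8\}$ and take $v\in\Cal S'$.
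On each of the paths, the edges of $K_v\sminus\{v\}$ are consecutive and unmarked, so they meet at most two blocks.
The skeleton edges of $K_v\sminus\{v\}$ thus have total length $<4\eta d=\frac14$.
In particular the skeleton vertices of $K_v$ lie in $\{\rho>7\}$, and the twigs attached to them are outer.
By \eqref{eq:twigs}, $\ell(K_v)\leq\frac12$. It follows that $\beta(K_v)=1$ whenever $\mu(K_v)\neq0$.

\emph{A good choice of marks.}
For $v\in\Cal S'$ and each possible value $K$ of $K_v$, we have
\begin{align*}
\mathbb E\big[(\pi_v+\one_{v\text{ marked}})\,\one_{K_v=K}\big]&\leq2\big(\tfrac2\eta\big)^{d+1}\pi_v\prod_{v'\in\partial K}\pi_{v'}\\
&\leq2e^{1/2}\big(\tfrac2\eta\big)^{d+1}\pi(K).
\end{align*}
Sum over $v\in\Cal S'$ and over the values $K$ with $\mu(K)\neq0$, and use \eqref{eq:mass}. We find that some choice of marks satisfies
\begin{equation}\label{eq:good}
\sum_{v\in\Cal S',\ \mu(K_v)\neq0}(\pi_v+\one_{v\text{ marked}})\leq C_d\,G.
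\end{equation}
Fix such a choice. If $g_d$ is small, the right side is $<1$. Then $\mu(K_v)=0$ for every marked $v\in\Cal S'$.

\emph{Summation by parts.}
Put $\nabla_v\varphi=\varphi(z_v)-\varphi(z_{v^-})$. On the vertices of $T$,
$$\varphi=\sum_{v\text{ marked}}\varphi(z_v)\,\one_{K_v}+\sum_{v\text{ unmarked}}\nabla_v\varphi\ \one_{K_v},$$
and consequently
$$\br\varphi_\Gamma=\sum_{v\text{ marked}}\mu(K_v)\,\varphi(z_v)+\sum_{v\text{ unmarked}}\mu(K_v)\,\nabla_v\varphi.$$
Let $n_p$ be the sum of the $\mu(K_v)$ over the marked $v$ with $z_v\in B(p,8)$.
The first sum equals $\sum_pn_p\varphi(p)$.
Also $\sum_pn_p=\sum_{v\text{ marked}}\mu(K_v)$ is the sum of the $\lambda_v$ over the marked edges with no marked ancestor. It therefore lies in $\Gamma^+$.

In the second sum, $\nabla_v\varphi=0$ on the edges of inner twigs. The same holds on the unmarked edges of $\Cal S\sminus\Cal S'$, since these have length $<2\eta$.
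The outer twigs contribute at most $CG$, by \eqref{eq:twigs}.
An unmarked $v\in\Cal S'$ has $|\nabla_v\varphi|\leq w_v\leq2\pi_v$. These edges contribute at most $C_dG$, by \eqref{eq:good}.
\end{proof}

\section{Continuation of the solutions in the Borel plane}\label{sec:borel}

\subsection{Proof of Proposition~\ref{prop:uniform}}

We keep the normalization of Section~\ref{sec:field}.

\emph{The finite set.}
Since $C_0$ does not depend on $d$, we can fix $d\geq C_0R/\log2$.
Let $R_2$ be the bound in Lemma~\ref{lem:apriori}\,(iii), and let $\Omega_R$ be the set of all sums
$$\sum_{p\in D'\cap B(z_0,R_1+8)}n_p\,t(p),\qquad n_p\in\Gamma,\quad|n_p|_\Gamma\leq R_2+1,\quad\sum_pn_p\in\Gamma^+.$$
This is a finite set of numbers of the form \eqref{eq:values}.

Consider a point of a trajectory at which $G$ is small. By Lemma~\ref{lem:apriori}\,(i), Lemma~\ref{lem:critical} applies there.
Take for $\varphi$ a fixed multiple of $\psi_p$. With Lemma~\ref{lem:apriori}\,(iii), this gives $|n_p|_\Gamma\leq R_2+1$.
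By Lemma~\ref{lem:apriori}\,(ii) it follows that $\sum_pn_pt(p)\in\Omega_R$.
Next take fixed multiples of the real and imaginary parts of $t-E$, a Lipschitz function equal to $t(p)$ on $B(p,10)$. This gives
$$\Big|\Phi-\br E-\sum_pn_p\,t(p)\Big|\leq C_dG.$$
Finally $|\br E|\leq2\sqrt G$ when $G\leq1$. We have proved that along every trajectory
\begin{equation}\label{eq:gain}
G\geq c\,\min\{1,\dist(\Phi,\Omega_R)^2\},
\end{equation}
with $c>0$ independent of the tree.

\emph{The flow.}
Parametrize $\gamma$ by arc length on $[0,\tau_1]$, where $\tau_1<R$.
For $|\xi|\leq\lambda_*$ the configurations in \eqref{eq:IT} have $L\leq1$, and the required bound on $I_T$ is immediate.
We may thus assume that $\tau_1>\tau_0:=\lambda_*/2$.
From now on constants may depend on $\gamma$, but never on $T$.

For $\sigma\in\Delta$, let $Z_\tau(\sigma)$ be the maximal solution of
$$\dot z_v=\dot\gamma(\tau)\,V_v,\qquad z_v|_{\tau=\tau_0}=z_v(\gamma(\tau_0)\sigma).$$
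Initially $G>0$, by Lemma~\ref{lem:terminal}. The solution is a trajectory, and along it $\Phi=\gamma(\tau)$.
The compact set $\gamma([\tau_0,\tau_1])$ avoids $\Omega_R$, so \eqref{eq:gain} gives $G\geq2g$ for some $g>0$.

Lemma~\ref{lem:lipschitz}\,(i) now gives
$$|\dot\rho_v|\leq C\rho_v,\qquad|\dot w_v|\leq Cw_v.$$
For the second inequality, use \eqref{eq:short} when $w_v<\rho_v$, and $|W_v|+|W_{v^-}|\leq C(2\rho_v+w_v)\leq3Cw_v$ otherwise.
Hence $\rho_v\geq2\rho_0$ and $L\leq L_0/2$ for suitable constants $\rho_0,L_0>0$.
The solution stays in a compact part of the domain of $V$, so it exists on all of $[\tau_0,\tau_1]$.
Moreover, if $\sigma_v=0$ then $z_v=z_{v^-}$ at all times.

Lift the motion of each vertex to $\widetilde X$. As the $V_v$ are bounded, there is $\zeta_0\in\,]0,\lambda_*/2]$ with $\zeta_0|V_v|\leq\rho_0$. For $|\zeta|<\zeta_0$ put
$$Z_{\tau,\zeta}=Z_\tau+\zeta\,V(Z_\tau):\ \Delta\to\widetilde X^T.$$
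Each vertex of each such configuration is joined to $z_0$ by a path of bounded length in $\{\rho\geq\rho_0\}$.
By the Arzel\`a--Ascoli theorem, all these vertices lie in one relatively compact open set $\Cal V\subset\widetilde X$.
We take $\Cal V$ to contain also the points $z_0+u$, $|u|\leq1$.

\emph{Analytic continuation.}
Put $u_v=t(z_v)-t(z_{v^-})$. These are local coordinates on $\widetilde X^T$, and $\Phi=\sum\lambda_vu_v$. Let
$$\varpi=\frac1{\lambda_{v_1}}\prod_{v\in T}f_v(z_v)\ du_{v_2}\wedge\ldots\wedge du_{v_n}.$$
Call a Lipschitz map $Z:\Delta\to\Cal V^T$ a \emph{cycle over $\xi$} if $\Phi\circ Z=\xi$, and $z_v=z_{v^-}$ on each face $\{\sigma_v=0\}$.
Formula \eqref{eq:IT} is the integral of $\varpi$ over the cycle $\sigma\mapsto(z_v(\xi\sigma))$.

Two uniformly close cycles over the same $\xi$ give the same integral.
Indeed, join them by the homotopy that is affine in the coordinates $t(z_v)$.
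It lies in the complex manifold $\{\Phi=\xi\}$ of dimension $n-1$, on which $\varpi$ is closed.
Its lateral faces lie in the submanifolds $\{\Phi=\xi,\ u_v=0\}$ of dimension $n-2$, on which $\varpi$ vanishes.
The claim follows from Stokes' theorem for Lipschitz chains. For $n=1$ the two cycles simply coincide.

Since $\br V=1$, and $V_v=V_{v^-}$ whenever $z_v=z_{v^-}$, the map $Z_{\tau,\zeta}$ is a cycle over $\gamma(\tau)+\zeta$.
It depends holomorphically on $\zeta$. So
$$I_{T,\tau}(\gamma(\tau)+\zeta)=\int_\Delta Z_{\tau,\zeta}^*\,\varpi$$
is holomorphic for $|\zeta|<\zeta_0$.
By the claim, $I_{T,\tau_0}=I_T$ near $\gamma(\tau_0)$, and $I_{T,\tau'}=I_{T,\tau}$ near $\gamma(\tau')$ whenever $\tau'$ is close to $\tau$.
These germs are therefore the analytic continuation of $I_T$ along $\gamma$.

\emph{The estimate.}
Let $\sigma,\sigma'\in\Delta$ be close. The straight segments between $Z_\tau(\sigma)$ and $Z_\tau(\sigma')$ stay in the open set of Lemma~\ref{lem:lipschitz}\,(ii).
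That lemma and Gronwall's inequality give
$$\|t(Z_{\tau,\zeta}(\sigma))-t(Z_{\tau,\zeta}(\sigma'))\|\leq(1+C'\zeta_0)\,e^{C'R}\sum_v|\sigma_v-\sigma'_v|.$$
The norm $\|\cdot\|$ is the $\ell^1$-norm in the coordinates $u_v$.
Hence each column of the matrix $(\partial u_{v_i}/\partial\sigma_{v_j})_{2\leq i,j\leq n}$ has $\ell^1$-norm at most $C$, almost everywhere.
By Hadamard's inequality its determinant is at most $C^{n-1}$ in modulus.
Since $\Delta$ has volume $\frac1{(n-1)!}$, the proposition is proved.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\gamma$, $\Cal V$ and $\zeta_0$ be as in Proposition~\ref{prop:uniform}.
Take $T\in\Cal T_{j,\nu}$, and put $n=|T|$ and $b=\lfloor\nu/k\rfloor$.
We claim that, on the discs of radius $\zeta_0/2$ along $\gamma$,
$$|\partial_\xi^{\,n-1-b}I_T|\leq\frac{C^\nu}{b!}\prod_v\sup_{\Cal V}|f_v|.$$
Recall that $n\leq2m\nu$.
If $b\leq n-1$, the claim follows from Cauchy's inequality and $\frac{(n-1-b)!}{(n-1)!}\leq\frac1{b!}$.
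If $b>n-1$, iterated integration along $\gamma$ contributes a factor $\frac{(R+\zeta_0)^{b-n+1}}{(b-n+1)!}$, and we use $\frac1{(b-n+1)!\,(n-1)!}\leq\frac{2^b}{b!}$.

By Lemma~\ref{lem:expansion}, the series \eqref{eq:expansion} is then dominated on these discs by $\sum_\nu C^\nu/\lfloor\nu/k\rfloor!<\infty$.
So $\Cal B_\alpha[\hat y]$ converges near $0$ and continues along $\gamma$.
\qed

\subsection{Proof of Theorem~\ref{thm:cm}}

Fix $(x,\epsilon)$ with $P_\epsilon(x)\neq0$. The series $\hat Y(z,r)=\hat y(r\cdot(z,\epsilon))$ is the formal solution of
$$r^k\,dY=\big(MY+f(r\cdot(z,\epsilon),Y)\big)\,\theta,\qquad\theta=\frac{dz}{P_\epsilon(z)}.$$
This is a system \eqref{eq:system} on $X=\mathbb{CP}^1\sminus\{P_\epsilon=0\}$, with $D=\{\infty\}$. Theorem~\ref{thm:main}\,(a) applies at a lift $z_0$ of $x$, and
\begin{equation}\label{eq:U}
U(s\cdot(x,\epsilon))=\sum_{\alpha=0}^{k-1}s^\alpha\,\Cal B_\alpha[\hat Y(x,\cdot)](s^k).
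\end{equation}
If $s(\tau)$ has length $<R$, then $\gamma=s^k$ has length $<R^k$. We take $\Sigma=\{s\mid s^k\in\Omega_{R^k}\}$, a set which contains $0$.
Its description follows from \eqref{eq:values}, because two integrals of $\theta$ from $x$ to $\infty$ differ by a period.

It remains to vary the point. Let $\Cal V$ be the set attached to $\gamma$ by Proposition~\ref{prop:uniform}.
Choose a simply connected domain $\Cal V'$ with $\Cal V\Subset\Cal V'\Subset\widetilde X$.
For $(x',\epsilon')$ near $(x,\epsilon)$, the function $t'=\int_{x'}^z\frac{dz}{P_{\epsilon'}}$ is holomorphic on $\Cal V'$ and uniformly close to $t$.
By the implicit function theorem there is a map $\phi:\Cal V\to\Cal V'$, close to the inclusion and holomorphic in $(z,x',\epsilon')$, with $t'\circ\phi=t$. It sends $z_0$ to a lift of $x'$.

Pull back by $\phi$ the system with parameter $\epsilon'$.
The result is a system on $\Cal V$ with the \emph{same} form $\theta$ and the same matrix $M$.
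Its right side is bounded for small $(r,Y)$, and is holomorphic in $(x',\epsilon')$.
The estimates in the proof of Theorem~\ref{thm:main} are uniform in these parameters.
Thus the right side of \eqref{eq:U} continues along $s(\tau)$ as a holomorphic function of $(s,x',\epsilon')$.

At $s=0$ this gives $|Y_\nu|\leq C^\nu\lfloor\nu/k\rfloor!$ on a small polydisc centered at $(x,\epsilon)$.
As $Y_\nu$ is a polynomial of degree $\leq\nu$, the same bound holds on the unit polydisc with a larger $C$. So $U$ converges near the origin.
For $s\neq0$, the map $(x',\epsilon')\mapsto s\cdot(x',\epsilon')$ is biholomorphic.
By the identity theorem, the continued function still depends locally only on $s\cdot(x',\epsilon')$.
It therefore defines the required continuation of $U$.
\qed

\subsection{Proof of Theorem~\ref{thm:counter}}

Put $z=x^2/h$. The first equation of \eqref{eq:counter} is solved by the Euler series $\hat y_1=\widehat{\Cal E}(z)=\sum_{q\geq0}q!\,z^{-q-1}$. Write
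$$\frac{\widehat{\Cal E}}{1-\widehat{\Cal E}}=\sum_{q\geq1}g_qz^{-q},\qquad
\phi(\sigma)=\sum_{q\geq1}\frac{g_q\,\sigma^q}{q!},\qquad
H(a)=\sum_{q\geq1}\frac{g_q\,a^{q+1/2}}{\Gamma(q+\frac32)},$$
where $\Gamma$ now denotes Euler's function. The first series is Gevrey of order 1, so the other two converge near $0$.

\emph{Reduction to $H$.}
The second equation gives $\hat y_2=\sum_{j\geq0}(h\partial_x)^j\sum_qg_qh^qx^{-2q-2}$. With $\zeta=x+\xi$, a comparison of Taylor series shows that
$$\Cal B[h\hat y_2](\xi)=\int_x^\zeta\phi\Big(\frac{\zeta-w}{w^2}\Big)\frac{dw}{w^2}.$$
Let $|x|$ be large. The form under the integral sign is holomorphic for $|\zeta|<2|x|$ and $|w|>|x|/2$, including $w=\infty$.
Split the integral as $\int_\infty^\zeta-\int_\infty^x$. The second part is holomorphic in the disc $|\zeta|<2|x|$.
In the first part substitute $w=\zeta/v$ and $a=-\frac1{4\zeta}$. It becomes
\begin{equation}\label{eq:abel}
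4a\int_0^1\phi\big(4av(1-v)\big)\,dv=4a\sum_{q\geq1}\frac{g_q\,q!\,(4a)^q}{(2q+1)!}=2\sqrt{\pi a}\,H(a).
\end{equation}

\emph{The singularities of $H$.}
Let $\Cal E_\pm(z)=\int_0^{\infty e^{\pm i\vartheta}}\frac{e^{-z\sigma}}{1-\sigma}\,d\sigma$, $0<\vartheta<2\pi$, be the two Borel sums of $\widehat{\Cal E}$.
They have $\widehat{\Cal E}$ as Gevrey expansion for $-\frac{5\pi}2<\arg z<\frac\pi2$ and for $-\frac\pi2<\arg z<\frac{5\pi}2$ respectively, and $\Cal E_+=\Cal E_-+2\pi i\,e^{-z}$.
For large $c$, the function $g=\Cal E_+/(1-\Cal E_+)$ is therefore holomorphic and bounded on
$$\{|z|\geq c,\ -\pi\leq\arg z\leq\tfrac\pi4\}\ \cup\ \{\Re z\geq c\}.$$
It has the Gevrey expansion $\sum g_qz^{-q}$ on the first set. On the ray $c+i\R^+$,
\begin{equation}\label{eq:ray}
g(z)=\sum_{j\geq1}(2\pi i)^je^{-jz}+O(1/z).
\end{equation}

Let $\Cal H$ be the path that comes from infinity along $\arg z=-\pi$, follows the lower half of the circle $|z|=c$, and leaves along $c+i\R^+$. The integral
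$$\frac1{2\pi i}\int_{\Cal H}e^{az}z^{-3/2}g(z)\,dz$$
is holomorphic in the quadrant $\Re a>0$, $\Im a>0$.
For $\frac\pi4<\arg a<\frac\pi2$, the vertical ray can be tilted to the direction $\frac\pi4$.
The integral is then the analytic Borel transform of a function with a Gevrey expansion on a sector of opening $>\pi$.
For small $a$ such a transform may be computed term by term (see \cite{Ba}), and Hankel's formula gives $H(a)$.
Thus $H$ continues to the quadrant.

Let $n\geq1$ be an integer, and let $a=n+i\eta$ with $\eta\to0+$. Consider the integral for $H'(a)$.
The first two pieces of $\Cal H$ and the remainder in \eqref{eq:ray} give bounded contributions.
For $j\neq n$, an integration by parts bounds $\int_c^{c+i\infty}e^{(a-j)z}z^{-1/2}dz$ by $Ce^{(n-j)c}$.
These terms have a bounded sum, because $2\pi e^{-c}<1$.
For $j=n$, the integral equals
$$ie^{i\eta c}\int_0^{+\infty}e^{-\eta s}(c+is)^{-1/2}\,ds,$$
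and its modulus is asymptotic to $\sqrt{\pi/\eta}$.
Hence $H'$ is unbounded near $a=n$.

\emph{Conclusion.}
Continue $\Cal B[h\hat y_2]$ from $\zeta=x$ along the circle $|\zeta|=|x|$ to the quadrant $\Re\zeta<0$, $\Im\zeta>0$.
By \eqref{eq:abel}, the branch obtained is holomorphic on the part of this quadrant where $|\zeta|<2|x|$, and it is singular at each boundary point $\zeta=-\frac1{4n}$.
The same is true of its derivative $\Cal B[\hat y_2]$.
Given any finite set, one of these points lies outside it, and is reached by a path of length $<10|x|$ that avoids the set after its starting point.
So $\Cal B[\hat y_2]$ is not endlessly continuable.
\qed

\end{document}
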